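\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}
\newtheorem{obs}[thm]{Observation}
\newtheorem{nots}[thm]{Notations}
\numberwithin{equation}{section}

\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Lo}{\mathrm{L}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Pf}{\mathfrak{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathcal{Z}}
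\newcommand{\Op}{\mathrm{Op}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\step}[2]{\medskip\noindent\underline{Step #1.} \textit{#2}}

\title[Shallow water waves over rough bottoms]{A sharp amplitude threshold for shallow water waves over rough bottoms in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Water waves, shallow water limit, rough topography, wave action, instability}
\subjclass[2020]{76B15, 35Q35, 35B27, 35B35}

\begin{document}

\begin{abstract}
We consider three-dimensional gravity water waves over a periodic bottom which varies on the scale of the depth. The variations may be large and need not be continuous. Let $\mu$ and $\ve$ be the shallow water and nonlinear parameters. We prove that long waves satisfy estimates uniform in $\mu$ on the time scale $1/\ve$ when $\ve\le c\sqrt\mu$, and we fully justify a weakly dispersive model in this range. We then prove that the restriction on $\ve$ is optimal up to a logarithm. For an open set of bottoms and $C\sqrt\mu\,|\log\mu|\le\ve\le\mu^\kappa$, there are long waves, prepared to any given order, whose $H^{10}$ norm exceeds any given power of $1/\mu$ within one wave period. This happens although bounded approximate solutions of every order exist on the time scale $1/\ve$.
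\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations}
A shallow water model is justified in two steps. One first shows that it is consistent with the water waves equations. One then needs solutions of the water waves equations which stay bounded in the shallow water limit. If $H_0$ is the depth, $L$ the wavelength, and $a_{\rm surf}$, $a_{\rm bott}$ the amplitudes of the surface and of the bottom, the relevant parameters are
\[
\mu=\frac{H_0^2}{L^2},\qquad \ve=\frac{a_{\rm surf}}{H_0},\qquad \beta=\frac{a_{\rm bott}}{H_0}.
\]
Emerald and Paulsen \cite{EP} carried out the first step for $\beta=O(1)$, with weakly dispersive models designed for waves passing over large submerged obstacles. Their definition of consistency presupposes bounded solutions on the time scale $1/\ve$.

The second step is well understood when the bottom is smooth on the scale of the wavelength. Estimates uniform in $\mu$ were obtained in \cite{AL,Ig}, on the time scale $1/\max(\ve,\beta)$ in \cite{AL}. The time scale $1/\ve$ was reached with surface tension in \cite{MG}, and recently without it by Fradin and Melinand \cite{FM}.

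Much less is known when the bottom varies on the scale of the depth, as reefs and fields of sand waves do. The equations are locally well posed over any bottom for fixed $\mu$ \cite{ABZ14}. Long wave models over large periodic bottoms were derived formally in \cite{RP}, and in three dimensions in \cite{CGNS}. Consistency results for rough bottoms with $\beta=\sqrt\mu$ are proved in \cite{CLS,GL}. The linear problem over a step is treated in \cite{Pa}, and a model equation with periodic coefficients in \cite{BDS}. These works leave open whether the nonlinear equations satisfy uniform estimates over such bottoms.

In the present work we answer this question for periodic bottoms in three dimensions. The answer depends on the ratio $\ve/\sqrt\mu$, which is the distance, counted in depths, that a fluid particle travels during one wave period. When this ratio is small, uniform estimates hold on the time scale $1/\ve$. When it exceeds a multiple of $|\log\mu|$, they can fail within one period. The reason is that the flow along the surface does not preserve area, and in two horizontal dimensions it can have attracting streamlines. Short waves carried by the long wave are compressed exponentially fast near these lines.

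The main tool, for both results, is a quadratic form which is almost conserved by the linearized equations. It is equivalent to the energy at low frequencies and to the wave action \cite{BG} at high frequencies, and its construction uses no regularity of the bottom.

Several ingredients come from earlier work. Measuring the preparation of the data by time derivatives is the method of \cite{BK}, used for large topography in \cite{BM,MG}. Norms of $L^1$ type in the Bloch variable are standard for amplitude equations \cite{SU}. The use of approximate solutions of very high order follows \cite{Gr}. The growth of short waves under the stretching of a flow goes back to \cite{FV}, and our escape function is of the kind used for internal wave attractors in \cite{CS}. Growth of Sobolev norms for two-dimensional waves with constant vorticity is studied in \cite{LMMT}.

\begin{nots}\leavevmode
\begin{itemize}
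\item We write $\Pf=|D|\langle D\rangle^{-1/2}$, and $(\cdot,\cdot)$ is the scalar product of $L^2(\R^2)$.
\item The Bloch--Wiener norm of a function on $\R^2$ is
\[
\|f\|_{A^s}=\int_{[-\frac12,\frac12]^2}\Big(\sum_{k\in\mathbb Z^2}\langle k\rangle^{2s}|\hat f(\theta+k)|^2\Big)^{1/2}\dd\theta .
\]
One has $H^s\subset A^s$ and $A^{k+2}\subset W^{k,\infty}$.
\item For $U=(\zeta,\psi)$, with $\psi$ taken modulo constants, we set
\[
|U|_s^2=\|\zeta\|_{H^s}^2+\|\Pf\psi\|_{H^s}^2,\quad [U]_s=\|\zeta\|_{A^s}+\|\Pf\psi\|_{A^s},\quad \|U\|_s=\sqrt\mu\,|U|_s+[U]_s .
\]
The Hilbert space with norm $|\cdot|_s$ is $\Hs^s$, and its scalar product is $(\cdot,\cdot)_s$. A wave of amplitude $\ve$ and length $\mu^{-1/2}$ has $\|U\|_s\approx\ve$.
\item The constants implicit in $\lesssim$ and $\approx$ never depend on $\mu$ or $\ve$.
\end{itemize}
\end{nots}

\subsection{The stability problem and main results}
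We take the depth as the unit of length. The fluid occupies $\{-h(x)<z<\zeta(t,x)\}$, with $x\in\R^2$, and $U=(\zeta,\psi)$ solves
\begin{equation}\label{WW}
\begin{cases}
\partial_t\zeta-\G[\zeta]\psi=0,\\[2pt]
\partial_t\psi+\zeta+\dfrac12|\nabla\psi|^2-\dfrac{(\G[\zeta]\psi+\nabla\zeta\cdot\nabla\psi)^2}{2(1+|\nabla\zeta|^2)}=0 .
\end{cases}
\end{equation}
The Dirichlet--Neumann operator is defined variationally: $(\G[\zeta]\psi,\psi)$ is the minimum of $\int|\nabla_{x,z}\phi|^2$ over the functions on the fluid domain with trace $\psi$ on the surface. We write $\G_0=\G[0]$. The variables of \cite{EP} are $\sqrt\mu\,x$, $\sqrt\mu\,t$, $\zeta/\ve$ and $\sqrt\mu\,\psi/\ve$. Thus one wave period is a time of order $\mu^{-1/2}$ here, and the time scale $1/\ve$ becomes $1/(\ve\sqrt\mu)$.

\begin{ass}
The depth $h$ is lower semicontinuous, $2\pi$-periodic in $x_1$ and $x_2$, and $0<h_{\min}\le h\le h_{\max}$. A number $\kappa\in(0,\frac12)$ is fixed, as small as one wishes, and $\mu^{1/\kappa}\le\ve\le\mu^\kappa$.
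\end{ass}

Over such a bottom the velocity of a long wave varies on the scale of the depth. Long waves must therefore be recognized by their slow variation in time.

\begin{Def}\label{def long}
A datum $U_0=(\zeta_0,\psi_0)\in H^\infty\times H^\infty$ is a \emph{long wave of order $n$ with constant $M$} if
\[
\|\partial_t^jU(0)\|_n\le M\ve\mu^{j/2}\quad(0\le j\le n),\qquad \|\psi_0\|_{L^2}+\||D|^{-1}\zeta_0\|_{L^2}\le M\ve/\mu ,
\]
where the time derivatives are computed from \eqref{WW}.
\end{Def}

In the variables of \cite{EP}, this says that $n$ time derivatives are bounded, and that $\psi_0\in L^2$ and $\zeta_0\in\dot H^{-1}$. Such data are plentiful. By Corollary \ref{cor data}, every low frequency long wave of the linearized equations becomes one after a correction of relative size $\ve$.

Let $\Pi=\mathbf 1_{[0,\omega_0^2]}(\G_0)$, where $\omega_0>0$ is a small constant depending only on $h$. We will compare \eqref{WW} with the system
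\begin{equation}\label{model}
\begin{cases}
\partial_t\zeta-\G_0\psi+\Pi\,\nabla\cdot(\zeta\nabla\psi)=0,\\
\partial_t\psi+\zeta+\frac12\Pi|\nabla\psi|^2=0 .
\end{cases}
\end{equation}
Like the model of precision $O(\mu\ve)$ in \cite{EP}, it combines the exact linear dynamics with a shallow water nonlinearity.

\begin{thm}[Stability]\label{thm stab}
Let $s\ge0$. There is an integer $n$ such that, for every $M$, there are $c,T,C,\mu_0>0$ with the following property. Let $\mu\le\mu_0$, let $U_0$ be a long wave of order $n$ with constant $M$, and let
\[
\text{\rm(i)}\quad t^*=\frac T{\ve\sqrt\mu}\ \text{ if }\ve\le c\sqrt\mu,\qquad\qquad \text{\rm(ii)}\quad t^*=\frac{T|\log\mu|}{\ve}\ \text{ otherwise}.
\]
Then \eqref{WW} has a unique smooth solution on $[0,t^*]$ with datum $U_0$, and
\[
\|U(t)\|_s+\mu^{-1/2}\|\partial_tU(t)\|_s\le C\ve .
\]
In case {\rm(i)}, the solution $W$ of \eqref{model} with datum $\Pi U_0$ is global, and on $[0,t^*]$
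\begin{equation}\label{error}
|U(t)-W(t)|_s\le C\frac{\ve}{\sqrt\mu}\big(\ve+\mu\ve\cdot\sqrt\mu\,t\big).
\end{equation}
\end{thm}

The second result involves the steady flows under a rigid lid. For $q\in\R^2$, let $\Phi_q$ be harmonic in $\Omega_0=\{-h<z<0\}$, with the natural Neumann condition on the whole boundary, and with $\Phi_q-q\cdot x$ periodic. Its surface velocity $\mathrm v_q=\nabla\Phi_q(\cdot,0)$ is a smooth vector field on the torus $\mathbb T^2$.

\begin{Def}
The bottom is \emph{focusing} if, for some $q$, the field $\mathrm v_q$ has a closed orbit in $\mathbb T^2$ whose transverse Floquet multiplier differs from $1$.
\end{Def}

\begin{thm}[Instability]\label{thm inst}
The focusing bottoms form an open subset of the periodic $C^1$ bottoms, which contains
\begin{equation}\label{example}
h=1-\beta(\cos x_1+\sin x_1\cos x_2)
\end{equation}
for all small $\beta\neq0$. Let the bottom be focusing, and let $n,N\ge1$. There are $M,C,\mu_0>0$ with the following property. If $\mu\le\mu_0$ and
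\[
C\sqrt\mu\,|\log\mu|\le\ve\le\mu^\kappa,
\]
then there is a long wave of order $n$ with constant $M$ whose solution is smooth on an interval $[0,t_1]$ and satisfies
\[
|U(t_1)|_{10}\ge\mu^{-N},\qquad t_1\le\frac{C|\log\mu|}{\ve}\le\frac1{\sqrt\mu}.
\]
\end{thm}

\begin{remark}\leavevmode
\begin{itemize}
\item In the time variable of \cite{EP}, the lifespan of the uniform estimates drops from at least $T/\ve$ to at most $C\sqrt\mu\,|\log\mu|/\ve$ across the threshold. By case (ii), the latter order of magnitude is exact.
\item The failure is invisible to a consistency analysis. By Proposition \ref{prop app}, bounded approximate solutions of every order exist on the time scale $1/\ve$ for all $\ve\le\mu^\kappa$.
\item The error \eqref{error} is $O(\ve+\mu\ve t)$ in the variables of \cite{EP}.
\item The growth in Theorem \ref{thm inst} is carried by short waves of very small energy. We do not prove that the wave breaks, nor that the models fail in the energy norm. We also do not decide whether the time scale $1/\ve$ is reached when $c\sqrt\mu\le\ve\le C\sqrt\mu\,|\log\mu|$.
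\end{itemize}
\end{remark}

\subsection{Outline}
In Section \ref{sec app} we construct approximate solutions of every order. Section \ref{sec action} is devoted to the wave action. Theorem \ref{thm stab} is proved in Section \ref{sec stab}, and Theorem \ref{thm inst} in Section \ref{sec inst}. The appendix contains the proofs of the elliptic estimates and the statements of the classical results that we use.

\section{Asymptotic expansions of long waves}\label{sec app}

From now on we write
\[
\delta=\sqrt\mu,\qquad \nu=\ve\delta,\qquad \rho=\ve/\delta .
\]

\subsection{The transformed equations}
Let $\mathcal S=\R^2\times(-h_{\min}/2,0)$. Consider a symmetric matrix field $\mathbf P=I+\mathbf Q$ on $\Omega_0$, where $\mathbf Q$ is small and vanishes outside $\mathcal S$. We define $\G_{\mathbf P}$ by minimizing $\int_{\Omega_0}\mathbf P\nabla_{x,z}\phi\cdot\nabla_{x,z}\phi$. Let $\chi(z)$ be a cut-off equal to $1$ near $0$ and to $0$ below $-h_{\min}/4$. The map $(x,z)\mapsto(x,z+\chi(z)\zeta(x))$ straightens the surface and does not move the bottom. It gives $\G[\zeta]=\G_{\mathbf P(\zeta)}$, where $\mathbf P(\zeta)$ is analytic in $(\zeta,\nabla\zeta)$.

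The velocity at the surface has components
\[
B=\frac{\G[\zeta]\psi+\nabla\zeta\cdot\nabla\psi}{1+|\nabla\zeta|^2},\qquad V=\nabla\psi-B\nabla\zeta .
\]
Let $\Hs$ be $\Hs^0$ with the norm $|U|^2=\langle U,U\rangle=(\zeta,\zeta)+(\G_0\psi,\psi)$. The operator $\Lo U=(\G_0\psi,-\zeta)$ is skew-adjoint on $\Hs$, and we put $\omega=|\Lo|=\G_0^{1/2}$. System \eqref{WW} reads
\begin{gather*}
\partial_tU=\F(U):=\Lo\big(U+g(U)\big),\\
g(U)=\Big(\tfrac12|\nabla\psi|^2-\tfrac12(1+|\nabla\zeta|^2)B^2,\ \G_0^{-1}(\G[\zeta]-\G_0)\psi\Big).
\end{gather*}
The map $g$ is the gradient in $\Hs$ of the non-quadratic part of Zakharov's Hamiltonian. In particular $dg(U)$ is symmetric. The next proposition is proved in Appendix \ref{A1}.

\begin{prop}\label{prop DN}\leavevmode
\begin{enumerate}[\rm(i)]
\item The operator $\Pf^{-1}\G_0\Pf^{-1}$ is invertible on every $H^s$, and differs from the identity by an operator of order $-2$. One has $|U|_s\approx|(1+\omega^2)^sU|$, and bounded functions of $\Lo$ are bounded for $|\cdot|_s$ and $[\cdot]_s$.
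\item For $|s|\le k$, the map $\mathbf Q\mapsto\Pf^{-1}\G_{\mathbf P}\Pf^{-1}\in\mathcal L(H^s)$ is analytic near $0$ in $L^\infty_zW^{k,\infty}_x$.
\item Let $s\ge2$. Near $0$ for $[\cdot]_{s+2}$, the maps $V,B$ and $g$ are analytic with values measured in $A^s$ and $[\cdot]_s$. The map $g$ vanishes to second order, and
\[
|dg(U)w|_s\lesssim[U]_{s+2}|w|_{s+2},\qquad |d^jg(U)(w_1,\dots,w_j)|_s\lesssim|w_1|_{s+2}\prod_{i\ge2}[w_i]_{s+2}.
\]
\item If $\mathfrak b$ is a symbol of order $\gamma\in\{0,\frac12\}$, then $\|[\G_{\mathbf P},\Op(\mathfrak b)]\varphi\|_{H^{-1/4}}\lesssim\|\varphi\|_{H^{\gamma-1/4}}$. The constant involves a fixed number of derivatives of $\mathfrak b$ and $\mathbf Q$.
\item If $\omega_0$ is small, the range of $\Pi$ consists of the superpositions of Bloch waves $e^{i\theta\cdot x}\varpi_\theta(x)$ with $\theta$ near $0$, and $\omega$ acts on them as multiplication by $\omega(\theta)$. The function $\omega(\theta)^2$ is smooth, with a nondegenerate minimum $0$ at $\theta=0$. Moreover $\varpi_{-\theta}=\overline{\varpi_\theta}$ and, in every $C^k$,
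\begin{equation}\label{bloch}
e^{-i\theta\cdot x}\nabla(e^{i\theta\cdot x}\varpi_\theta)=i\,\mathrm v_\theta+O(|\theta|^2).
\end{equation}
\end{enumerate}
\end{prop}

On $\Pi\Hs$ the norms $|\cdot|_s$ are all equivalent, and so are the norms $[\cdot]_s$. We drop the index there. By (v) and the Cauchy--Schwarz inequality in $\theta$, for $W\in\Pi\Hs$,
\begin{equation}\label{bern}
[\mathbf 1_{\omega\le\delta}W]\lesssim\delta|W|,\quad [\mathbf 1_{\omega>\delta}\,\omega^{-1}W]\lesssim|\log\delta|^{\frac12}|W|,\quad[\mathbf 1_{\omega>\delta}\,\omega^{-2}W]\lesssim\delta^{-1}|W| .
\end{equation}

\begin{obs}
The shape derivative formula $d\G[\zeta](\eta)\psi=-\G[\zeta](B\eta)-\nabla\cdot(V\eta)$ holds over any bottom \cite{ABZ11,La}. Define
\[
\M(\eta,\varphi)=(\eta,\varphi-B\eta),\quad \A_a(\eta,\varphi)=(\G[\zeta]\varphi,-a\eta),\quad \T(\eta,\varphi)=(-\nabla\cdot(V\eta),-V\cdot\nabla\varphi).
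\]
The formula gives the usual expression of the linearized operator in the good unknown,
\begin{equation}\label{lin1}
d\F(U)=\M^{-1}(\A_{a'}+\T)\M,\qquad a'=1+V\cdot\nabla B .
\end{equation}
If $U$ depends on time, then with $a=a'+\partial_tB$ and $\A=\A_a$,
\begin{equation}\label{lin2}
\M\big(\partial_t-d\F(U)\big)=\D\M,\qquad \D:=\partial_t-\A-\T .
\end{equation}
For a solution of \eqref{WW}, $a$ is the Rayleigh--Taylor coefficient.
\end{obs}

\subsection{Multi-scale expansions}
Each argument below has finitely many steps, and each step uses finitely many derivatives. We write $u=O(\vartheta)$, for a function of $(t,x)$, if
\[
\|\partial_t^ju\|_k\lesssim\vartheta\,\delta^j\qquad\text{for all }j,k\le n'
\]
on the time interval considered. We write $u=O_2(\vartheta)$ if the same holds with $|\cdot|_k$ in place of $\|\cdot\|_k$. The integer $n'$ may decrease from one step to the next, but it is as large as we wish if $n$ is large enough. Constants depend on $h,\kappa,n,M$, and $\mu$ is small in terms of them. By Proposition \ref{prop DN}, if $U=O(\ve)$ then $g(U)=O(\ve^2)$, and $dg(U)$ gains a factor $\ve$ in both notations.

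We first solve the low frequency part of the equations.

\begin{lemma}\label{lem low}
Let $f=O(\ve^2)$ take values in $\Pi\Hs$, and let $W$ solve the ordinary differential equation
\[
\partial_tW=\Lo\big(W+\Pi g(W)+f\big)
\]
in $\Pi\Hs$, with $\|\partial_t^jW(0)\|_0\lesssim\ve\delta^j$ for $j\le n'$. Then $W$ exists on $[0,T/\nu]$ for some $T>0$, and $W=O(\ve)$.

If $(W',f')$ is another such pair, with the same time derivatives at $t=0$ up to order $n'$, and if $f-f'=O_2(\ve\vartheta)$, then $W-W'=O_2(\vartheta)$.
\end{lemma}

\begin{proof}
Suppose that $\partial_tu=\Lo((1+K)u+F)$, where $K(t)$ is self-adjoint and $\|K\|\le\frac12$. Then
\begin{equation}\label{relE}
\frac{\dd}{\dd t}\Big(\tfrac12\langle(1+K)u,u\rangle+\langle F,u\rangle\Big)=\tfrac12\langle\dot Ku,u\rangle+\langle\dot F,u\rangle ,
\end{equation}
and therefore
\begin{equation}\label{basic}
\sup_{[0,t]}|u|\lesssim|u(0)|+\sup_{[0,t]}|F|+\int_0^t\big(\|\dot K\|\,|u|+|\dot F|\big).
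\end{equation}
Fix $k_*\ge5$ and put $W_k=\partial_t^kW$. We make the bootstrap assumption
\[
|W_k|\le A\rho\delta^k\quad(k\le k_*),\qquad [W_k]\le A'\ve\delta^k\quad(k\le k_*-2).
\]
Each $W_k$ solves an equation of the above form. For $k=0$ we take $K=\Pi\int_0^1dg(sW)\dd s$ and $F=f$. For $k\ge1$ we take $K=\Pi\,dg(W)$ and $F=\partial_t^kf+\Pi(\partial_t^kg(W)-dg(W)W_k)$. The nonlinear terms in $F$ and $\dot F$ are multilinear in at least two of $W_1,\dots,W_k$. We measure the factor of highest index in $|\cdot|$. The others have index at most $k_*-2$, and we measure them in $[\cdot]$. This gives
\[
\|K\|\le C_1\ve,\quad\|\dot K\|\le C_1\nu,\quad|F|\le C_1\ve\rho\delta^k,\quad|\dot F|\le C_1\nu\rho\delta^k,
\]
with $C_1=C_1(A,A')$. By \eqref{basic}, $|W_k|\le(C_0+C_2(\ve+T))\rho\delta^k$, where $C_0$ does not depend on $A,A'$ and $C_2=C_2(A,A')$.

Next let $\tilde F=\Pi g(W)+f$. Where $\omega>\delta$, the equation gives $W_k=\Lo^{-2}W_{k+2}-\Lo^{-1}\partial_t^{k+1}\tilde F-\partial_t^k\tilde F$. By \eqref{bern}, for $k\le k_*-2$,
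\begin{align*}
[W_k]&\lesssim\delta|W_k|+\delta^{-1}|W_{k+2}|+|\log\delta|^{\frac12}|\partial_t^{k+1}\tilde F|+[\partial_t^k\tilde F]\\
&\lesssim\big(A+C_2\,\ve|\log\delta|^{\frac12}\big)\ve\delta^k .
\end{align*}
The bootstrap closes if we choose $A$ large, then $A'$ large, then $T$ and $\mu$ small.

The difference $u=W-W'$ solves an equation of the above form with $F=f-f'$ and $K=\Pi\int_0^1dg(W'+su)\dd s$. Here $\|\partial_t^jK\|\lesssim\ve\delta^j$. We apply \eqref{basic} and Gronwall's lemma to $\partial_t^ku$, by induction on $k$. Since $\nu t\le T$, we obtain $|\partial_t^ku|\lesssim\vartheta\delta^k$.
\end{proof}

\begin{prop}\label{prop app}
Let $N\ge1$, let $n$ be large enough, and let $U_0$ be a long wave of order $n$. There are $T>0$ and a smooth function $U^a$ on $[0,T/\nu]$ with $U^a(0)=U_0$ and
\begin{equation}\label{eq app}
\begin{gathered}
\partial_tU^a=\Lo\big(U^a+g(U^a)+r\big),\\
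U^a=O(\ve),\qquad(1-\Pi)U^a=O(\ve^2),\qquad r=O(\mu^N).
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
Write $U_L=\Pi U$, $U_H=(1-\Pi)U$ and $\vartheta=\delta+\ve$. Let $U^0$ be the Taylor polynomial of degree $n-1$ of the formal solution, multiplied by a cut-off in $\delta t$. Then $U^0=O(\ve)$. The formal solution satisfies $U_H=\Lo^{-1}\partial_tU_H-(1-\Pi)g(U)$ at $t=0$, so $U^0_H=O(\ve\vartheta)$. We define $U^{j+1}$ by
\begin{align*}
U_H^{j+1}&=\Lo^{-1}\partial_tU_H^j-(1-\Pi)g(U^j),\\
\partial_tU_L^{j+1}&=\Lo\big(U_L^{j+1}+\Pi g(U_L^{j+1})+f^j\big),\qquad f^j=\Pi\big(g(U^j)-g(U_L^j)\big),
\end{align*}
with $U_L^{j+1}(0)=\Pi U_0$. The formal solution is a fixed point of this scheme. Hence $U^j$ has the same time derivatives as the formal solution at $t=0$, up to order $n-1-j$. By induction, Lemma \ref{lem low} applies at each step and gives
\[
U^j=O(\ve),\qquad U^j_H=O(\delta^j\ve\vartheta+\ve^2).
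\]
Suppose that the low and high parts of $U^{j+1}-U^j$ are $O_2(\ell_j)$ and $O_2(m_j)$. The first line of the scheme gives $m_{j+1}\lesssim\vartheta m_j+\ve\ell_j$. The differential of $U\mapsto g(U)-g(U_L)$ is
\[
w\mapsto dg(U)w_H+\big(dg(U)-dg(U_L)\big)w_L ,
\]
so $f^{j+1}-f^j=O_2(\ve m_j+\ve\vartheta\ell_j)$. Lemma \ref{lem low} then gives $\ell_{j+1}\lesssim m_j+\vartheta\ell_j$. Thus $\ell_j+\vartheta^{-1/2}m_j$ gains a factor $\vartheta^{1/2}\lesssim\mu^{\kappa/2}$ at each step. The residual of $U^{j+1}$ is
\[
r=f^j-f^{j+1}+\Lo^{-1}\partial_t(U_H^{j+1}-U_H^j)-(1-\Pi)\big(g(U^{j+1})-g(U^j)\big).
\]
We take $U^a=U^{j+1}$ with $j$ large in terms of $N$ and $\kappa$. All the iterates are smooth, by elliptic regularity.
\end{proof}

\begin{cor}\label{cor data}
Let $N,n\ge1$. Let $U^\flat\in\Pi\Hs$ satisfy $|\Lo^jU^\flat|\lesssim\rho\delta^j$ for $-1\le j\le n_1$, with $n_1$ large enough. There is $U^a$ satisfying \eqref{eq app} on $[0,1/\delta]$, such that $U^a(0)$ is a long wave of order $n$ and
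\[
\|U^a(t)-e^{t\Lo}U^\flat\|_n\lesssim\ve^2 .
\]
\end{cor}

\begin{proof}
By \eqref{bern}, $e^{t\Lo}U^\flat=O(\ve)$. The two proofs above are unchanged if $g$ is replaced by $\chi_0(\delta t)g$, where $\chi_0$ is smooth, equal to $0$ near $-1$, and equal to $1$ on $[-\frac12,\infty)$. We apply them from the time $t_0=-1/\delta$, with the datum $e^{t_0\Lo}U^\flat$, and we may assume that $N\ge n+2/\kappa$. With $F=\chi_0g(U^a)+r=O(\ve^2)$, Duhamel's formula and an integration by parts give
\[
U^a-e^{t\Lo}U^\flat=\Lo\int_{t_0}^te^{(t-s)\Lo}F\dd s=e^{(t-t_0)\Lo}F(t_0)-F(t)+\int_{t_0}^te^{(t-s)\Lo}\partial_sF\dd s .
\]
The second expression gives the stated bound. The first gives $|\Lo^{-1}U^a(0)|\lesssim\rho/\delta$, which yields the low frequency condition of Definition \ref{def long}. Finally, the time derivatives of $U^a$ at $t=0$ differ from those computed from \eqref{WW} by at most a multiple of $\mu^N$.
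\end{proof}

\section{Derivation of an almost conserved wave action}\label{sec action}

Over a rough bottom $\nabla V$ has size $\ve$, so a direct energy estimate for $\D$ gives the growth rate $\ve$. The next result replaces this rate by $\nu+\ve^2$.

\begin{prop}\label{prop action}
There is an integer $k_0$ with the following property. Assume that, in $W^{k_0,\infty}$,
\begin{equation}\label{coef}
\|(\zeta,a-1,V)\|\lesssim\ve,\qquad\|\partial_t(\zeta,a,V)\|\lesssim\nu .
\end{equation}
Then there are symmetric bilinear forms $\E=\E_t$ such that $\E(v,v)\approx|v|_{-1/4}^2$ and, for smooth $v,w$,
\begin{gather}
\Big|\frac{\dd}{\dd t}\E(w,v)-\E(\D w,v)-\E(w,\D v)\Big|\lesssim(\nu+\ve^2)\,|w|_{-1/4}|v|_{-1/4},\label{act1}\\
\Big|\E(w,v)-\frac\pi2(w,v)_{-1/4}\Big|\lesssim\big(\ve|w|_{-1/4}+|w|_{-3/4}\big)|v|_{-1/4}.\label{act2}
\end{gather}
\end{prop}

\begin{proof}
We regard $p=(a,\mathbf P)$ as a free parameter near $p_0=(1,I)$. The norms $\|\cdot\|$ of $V$ and of the variations $\dot p$ are taken in $L^\infty_zW^{k,\infty}_x$, for a fixed $k$. For $v=(\eta,\varphi)$ and $v'=(\eta',\varphi')$, set
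\[
\langle v,v'\rangle_p=(a\eta,\eta')+(\G_{\mathbf P}\varphi,\varphi'),\qquad \mathsf m(v,v')=(\eta,V\cdot\nabla\varphi')+(\eta',V\cdot\nabla\varphi).
\]

\step{1}{Algebraic identities.} The operator $\A=\A(p)$ is skew-symmetric for $\langle\cdot,\cdot\rangle_p$. A direct computation gives
\begin{equation}\label{alg}
\langle\T v,v'\rangle_p=-\mathsf m(v,\A v'),\qquad\mathsf m(\T v,v')+\mathsf m(v,\T v')=0 .
\end{equation}
Freeze the time. The group $e^{s\T}$ transports $\eta$ as a density and $\varphi$ as a function along the flow of $V$. This flow extends to $\Omega_0$ as the flow of $(\chi(z)V,0)$, which does not move the bottom. Changing variables, we find a smooth curve $p_s$ through $p$ such that
\begin{equation}\label{cov}
\langle e^{s\T}v,e^{s\T}v'\rangle_p=\langle v,v'\rangle_{p_s},\qquad\A(p)e^{s\T}=e^{s\T}\A(p_s).
\end{equation}
Its derivative $\dot p_V$ at $s=0$ is bilinear in $(p,V)$ and involves one derivative of each, so $\|\dot p_V\|\lesssim\ve$. By \eqref{alg} and \eqref{cov},
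\[
\mathsf c(v,v'):=\mathsf m(\A v,v')+\mathsf m(v,\A v')=-\frac{\dd}{\dd s}\Big|_{s=0}\langle v,v'\rangle_{p_s}.
\]
By Proposition \ref{prop DN}(ii), $\mathsf c$ is therefore a bounded form on $\Hs^0$. It is linear in $V$ and smooth in $p$. We also have $|\mathsf m(v,v')|\lesssim\|V\|\,|v|_{-1/4}|v'|_{3/4}$.

\step{2}{Definition of $\E$.} For $|s|\le2$, the operator $\A(p):\Hs^{s+1/2}\to\Hs^s$ is smooth in $p$ and close to $\Lo$. Hence it is skew-adjoint, and the spaces $\Hs^s$ are the domains of its powers in this range. For $\sigma\ge1$ let $R^\pm=(\sigma\mp\A)^{-1}$ and $Q_\sigma=R^+R^-$. The spectral theorem gives, for $|s|\le1$ and $0\le\gamma\le1$,
\begin{equation}\label{res}
|R^\pm v|_{s+\gamma/2}\lesssim\sigma^{\gamma-1}|v|_s,\qquad\int_1^\infty|R^+v|_0^2\dd\sigma\approx|v|_{-1/4}^2 .
\end{equation}
We define the quadratic form $\E=\E_0+\E_1$ by
\[
\E_0(v)=\int_1^\infty\langle R^+v,R^+v\rangle_p\dd\sigma,\qquad\E_1(v)=\int_1^\infty\mathsf m(R^-v,R^+v)\dd\sigma .
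\]
The definition of $\mathsf c$ yields $\mathsf m(R^-v,w)=\mathsf m(v,R^+w)-\mathsf c(R^-v,R^+w)$. We use this with $w=R^+v$, and average with the identity obtained by changing $\A$ into $-\A$. Since $\int_1^\infty((R^+)^2+(R^-)^2)\dd\sigma=2Q_1$, we get
\begin{equation}\label{E1}
\E_1(v)=\mathsf m(v,Q_1v)+\frac12\int_1^\infty\Big(\mathsf c\big(R^+v,(R^-)^2v\big)-\mathsf c\big(R^-v,(R^+)^2v\big)\Big)\dd\sigma .
\end{equation}

\step{3}{Bounds.} The operator $Q_1$ maps $\Hs^{-1/4}$ to $\Hs^{3/4}$. By \eqref{res}, the integrand in \eqref{E1} is at most $C\|V\|\sigma^{-2}|v|_{-1/4}^2$. Thus $|\E_1(v)|\lesssim\|V\|\,|v|_{-1/4}^2$, and $\E(v)\approx|v|_{-1/4}^2$.

The derivative of $R^\pm$ in a direction $\dot p$ is $\pm R^\pm\dot\A R^\pm$. The operator $R^\pm\dot\A$ is bounded on $\Hs^s$ by $C\|\dot p\|$, uniformly in $\sigma$. So the derivative obeys the same bounds as $R^\pm$, with an extra factor $\|\dot p\|$. Differentiating $\E_0$ and \eqref{E1}, we obtain
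\begin{equation}\label{lip}
|d_p\E_0(v)\dot p|\lesssim\|\dot p\|\,|v|_{-1/4}^2,\qquad|d_p\E_1(v)\dot p|\lesssim\|V\|\,\|\dot p\|\,|v|_{-1/4}^2 .
\end{equation}

\step{4}{Proof of \eqref{act1}.} By \eqref{lip} and \eqref{coef}, the time dependence of $(p,V)$ contributes at most $C\nu|v|_{-1/4}^2$. It remains to differentiate $\E(v)$ in the direction $\A v+\T v$.

The derivative of $\E_0$ in the direction $\A v$ is zero. Since $2\A Q_\sigma=R^+-R^-$, its derivative in the direction $\T v$ is, by \eqref{alg},
\[
2\int_1^\infty\langle\T v,Q_\sigma v\rangle_p\dd\sigma=-\int_1^\infty\mathsf m(v,R^+v-R^-v)\dd\sigma .
\]
Since $\A R^-=1-\sigma R^-$ and $\A R^+=\sigma R^+-1$, the derivative of $\E_1$ in the direction $\A v$ is the opposite of this integral. The two terms cancel.

Finally, \eqref{alg} and \eqref{cov} show that $\E_1(e^{s\T}v)$, computed with $p$, equals $\E_1(v)$, computed with $p_s$. So the derivative of $\E_1$ in the direction $\T v$ is $d_p\E_1(v)\dot p_V$, which is at most $C\ve^2|v|_{-1/4}^2$. Polarization gives \eqref{act1}.

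\step{5}{Proof of \eqref{act2}.} By Step 3, we may replace $\E$ by the form $\E_0$ at $p_0$, which is $\int_1^\infty\langle(\sigma^2+\G_0)^{-1}w,v\rangle\dd\sigma$. By Proposition \ref{prop DN}(i), $\G_0-\langle D\rangle$ is bounded on every $\Hs^s$. The resolvent identity then shows that, modulo operators of order $-1$,
\[
\int_1^\infty(\sigma^2+\G_0)^{-1}\dd\sigma\equiv\int_1^\infty(\sigma^2+\langle D\rangle)^{-1}\dd\sigma\equiv\frac\pi2\langle D\rangle^{-1/2}.
\]
The forms $\langle\cdot,\cdot\rangle$ and $(\cdot,\cdot)_0$ differ by a form of order $-2$, and \eqref{act2} follows.
\end{proof}

\begin{obs}\label{obs diff}
The coefficients of $U^a$ satisfy \eqref{coef}. Let $U$ solve \eqref{WW}, let $u=U-U^a$, and let $v=\M u$, where $\M$ and $\D$ are computed from $U^a$. As long as $|u|_4$ is small, \eqref{lin2} and Proposition \ref{prop DN}(iii) give
\begin{equation}\label{diff}
|\D v|_{-1/4}\lesssim|u|_4^2+\mu^N,\qquad|u|_{-1}\lesssim|v|_{-1/4},\qquad|v|_{3/4}\lesssim|u|_2 .
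\end{equation}
On any interval where $(\nu+\ve^2)t\lesssim1$, Proposition \ref{prop action} yields
\begin{equation}\label{duh}
|v(t)|_{-1/4}\lesssim|v(0)|_{-1/4}+\int_0^t|\D v|_{-1/4}.
\end{equation}
This covers the interval $[0,t^*]$ in both cases of Theorem \ref{thm stab}.
\end{obs}

\section{Uniform estimates below the threshold}\label{sec stab}

Let $U^a$ be given by Proposition \ref{prop app}. We set $\nu'=\nu$ in case (i) and $\nu'=\ve$ in case (ii).

\subsection{The flow along the surface}

\begin{prop}\label{prop frame}
Fix $k$, and let $c$ and $T$ be small. There are vector fields $e_1,e_2$ on $[0,t^*]\times\R^2$, bounded in $W^{k,\infty}$, whose matrix is within $\frac12$ of the identity, and such that
\begin{equation}\label{frame}
\|\partial_te_j+V\cdot\nabla e_j-e_j\cdot\nabla V\|_{W^{k,\infty}}\lesssim\nu' .
\end{equation}
Here $V$ is the velocity of $U^a$.
\end{prop}

\begin{proof}
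In case (ii) we take the canonical basis. In case (i) we show that the flow of $V$ stays close to the identity.

\step{1}{Local decay.} For $Z\in\Pi\Hs$, let $Z^\nabla$ be the gradient of its second component. By Proposition \ref{prop DN}(v), any derivative of $(e^{t\Lo}Z)^\nabla$ at a point $x$ is a sum of two integrals $\int e^{\pm it\omega(\theta)}m(\theta,x)z_\pm(\theta)\dd\theta$. Here $m$ is bounded, and $z_\pm$ are the Bloch coefficients of $Z$, normalized in energy. We have $|\nabla\omega|\approx1$, and the level curves of $\omega$ have length $O(\omega)$. Let $\|\cdot\|_{\rm loc}$ be the norm of $L^2_tW^{k+2,\infty}$ over a ball of radius $2$. Plancherel's identity in $t$, the coarea formula and the Sobolev embedding give, uniformly in the ball,
\begin{equation}\label{kato}
\|(e^{t\Lo}Z)^\nabla\|_{\rm loc}\lesssim|\omega^{1/2}Z| .
\end{equation}

\step{2}{The displacement.} Let $f=\Pi(g(U^a)+r)=O(\ve^2)$, let $Z_0=\Lo^{-1}\Pi U^a$, and let $Z_j=\partial_t^jZ_0$. Then $\partial_tZ_j=\Lo Z_j+\partial_t^jf$. By Definition \ref{def long}, for $j\le2$,
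\[
|Z_j(0)|+\int_0^{T/\nu}|\partial_t^jf|\lesssim\rho\delta^{j-1}.
\]
For $j\le1$, Duhamel's formula and \eqref{kato} bound the part of $Z_j^\nabla$ with $\omega\le\delta$ by $\rho\delta^{j-1/2}$. Where $\omega>\delta$ we write $Z_j=\Lo^{-1}Z_{j+1}-\Lo^{-1}\partial_t^jf$. The first term has the same bound, again by \eqref{kato}. The second is at most $C\ve^2\delta^{j-1}$ in the norm $[\cdot]$, so it contributes $\ve^2\delta^{j-1}\nu^{-1/2}\le\rho\delta^{j-1/2}$. Hence $Y=Z_0^\nabla$ satisfies
\[
\|Y\|_{\rm loc}\lesssim\rho\delta^{-1/2},\qquad\|\partial_tY\|_{\rm loc}\lesssim\rho\delta^{1/2},\qquad\|Y\|_{W^{k+2,\infty}}\lesssim\delta|Z_0|+\delta^{-1}[\Pi U^a]\lesssim\rho .
\]
Since $\partial_tZ_0=\Pi U^a+f$ and $\ve^2\le\nu$, we have $V=\partial_tY+E$ with $\|E\|_{W^{k+2,\infty}}\lesssim\nu$.

\step{3}{Conclusion.} As $\rho\le c$, the map $\Psi_t=\mathrm{id}-Y(t,\cdot)$ is a diffeomorphism close to the identity. The flow of $V$ is $X_t=\Psi_t^{-1}\circ\tilde X_t\circ\Psi_0$, where $\tilde X_t$ is the flow of $(E-V\cdot\nabla Y)\circ\Psi_t^{-1}$. By Step 2, the norm of this field in $L^1_tW^{k+1,\infty}$ over any unit ball is at most $C(T+\rho^2)$. For $T$ and $c$ small, the trajectory starting at the center stays in the ball. Gronwall's lemma then gives $\|X_t-\mathrm{id}\|_{W^{k+1,\infty}}\lesssim T+\rho$. We take $e_j=(\partial_jX_t)\circ X_t^{-1}$, for which the left-hand side of \eqref{frame} vanishes.
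\end{proof}

\subsection{A polynomial bound for the highest derivatives}

\begin{prop}\label{prop high}
Let $m$ be a large integer, and let $T$ be small. Let $U$ be a smooth solution with datum $U_0$ on a subinterval $[0,t_0]$ of $[0,t^*]$, with $|U-U^a|_{m-2}\le\nu^2$. Then $|U|_{m-1}\le\nu^{-7}$ on $[0,t_0]$.
\end{prop}

\begin{proof}
In this proof $V,B,a,\M,\D$ are computed from $U$. Time derivatives of $U-U^a$ are controlled through the equations. Since $m$ is large, \eqref{coef} and \eqref{frame} therefore hold for $U$. Also $B=\partial_t\zeta+V\cdot\nabla\zeta$ is bounded by $C\nu'$ in $W^{k_0,\infty}$, and $|U|_{m-2}\le\delta^{-1}$.

\step{1}{The good unknowns.} For a list of indices $I=(i_1,\dots,i_l)$, put $v_I=\M\partial^IU$. Below, $I$ has length $m$ and $J$ has length $m-1$. Let $\X^s=H^s\times H^{s+1/2}$ and
\[
\Z=\delta^{-1}+\sum_I|v_I|_{-1/4}.
\]
Low frequencies are bounded by $C\delta^{-1}$, and
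\begin{equation}\label{dv}
\partial_lv_J=v_{(J,l)}-(0,\partial_lB\,\partial^J\zeta).
\end{equation}
It follows that
\[
\|v_I\|_{\X^{-1/4}}+\|v_J\|_{\X^{3/4}}+\|\nabla U\|_{H^{m-5/4}}\lesssim\Z,
\]
and in particular $|U|_{m-1}\lesssim\Z$. Interpolating with $|U|_{m-2}\le\delta^{-1}$, we get
\begin{equation}\label{lot}
\|v_I\|_{\X^{-3/4}}+\|v_J\|_{\X^{1/4}}+\|\nabla U\|_{H^{m-7/4}}\lesssim\delta^{-1/5}\Z^{4/5}\lesssim\nu\Z+\nu^{-4}\delta^{-1}.
\end{equation}
We call a term \emph{negligible} if its norm in $\X^{-1/4}$ is at most $C(\nu'\Z+\nu^{-4}\delta^{-1})$.

\step{2}{Differentiation of the equations.} For small $\tau\in\R^2$, let $\F_\tau$ be the vector field of \eqref{WW} over the bottom $h(\cdot+\tau)$. Let $\tilde\chi(z)$ equal $1$ on the support of $\chi$ and vanish below $\mathcal S$. The fluid domain is the image of $\Omega_0$ under
\[
(x,z)\mapsto\big(x-(1-\tilde\chi(z))\tau,\ z+\chi(z)\zeta(x)\big),
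\]
which is a translation below $\mathcal S$. So $\tau$ enters only as an analytic parameter in $\mathbf Q$. By \eqref{lin1} and Proposition \ref{prop DN}, the operator $d\F_\tau(U)$, from $H^{5/4}\times H^{5/4}$ to $H^{1/4}\times H^{1/4}$, is analytic in $\tau$ and in $U$, the latter being measured in a fixed norm $[\cdot]_k$. In the same way, $[\partial_j,\G[\zeta]]$ has order $1$.

We differentiate the identity $\F(U)(\cdot+\tau)=\F_\tau(U(\cdot+\tau))$ $m$ times at $\tau=0$. With $I_l$ denoting $I$ without its $l$-th entry, this gives
\[
\partial_t\partial^IU=d\F(U)\partial^IU+\sum_{l=1}^m[\partial_{i_l},d\F(U)]\,\partial^{I_l}U+R_I .
\]
In each term of $R_I$, one factor carries at most $m-2$ derivatives and the others carry at most $m/2$. Hence $\|R_I\|_{H^{1/4}}\lesssim\delta^{-1}+\|\nabla U\|_{H^{m-7/4}}$, and $\M R_I$ is negligible.

Let $\M_j=\partial_j\M$ and $\mathcal L=\A_{a'}+\T$. By \eqref{lin1},
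\[
\M[\partial_j,d\F(U)]\M^{-1}=[\partial_j,\A_{a'}]+[\partial_j,\T]+[\mathcal L,\M_j].
\]
We apply the three terms to $v_J$. The first is bounded by $\|v_J\|_{\X^{1/4}}$, so it is negligible. The second is $-\partial_jV\cdot\nabla v_J$ plus a negligible term. For the third, with $B_j=\partial_jB$,
\[
[\mathcal L,\M_j](\eta,\varphi)=\Big(-\G[\zeta](B_j\eta),\ B_j\G[\zeta]\varphi+(V\cdot\nabla B_j-B_j\nabla\cdot V)\eta\Big).
\]
This is bounded by $C\nu'\|v_J\|_{\X^{3/4}}$, so it is negligible too. Using \eqref{lin2} and \eqref{dv}, we conclude that
\begin{equation}\label{tensor}
\D v_I=-\sum_{l=1}^m\sum_{j=1}^2\partial_{i_l}V^j\,v_{(I_l,j)}+\text{negligible terms}.
\end{equation}

\step{3}{Contraction with the frame.} For $j_1,\dots,j_m\in\{1,2\}$, let $\tilde v=\sum_Ie_{j_1}^{i_1}\cdots e_{j_m}^{i_m}v_I$. For a function $b(t,x)$,
\[
\D(bv)=b\,\D v+(\partial_tb+V\cdot\nabla b)v-\big([\G[\zeta],b]\varphi,0\big).
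\]
For $v=v_I$ the commutator is negligible, by Proposition \ref{prop DN}(iv) and \eqref{lot}. By \eqref{frame}, the terms $\partial_tb+V\cdot\nabla b$ cancel the sum in \eqref{tensor}, up to negligible terms. Thus $\D\tilde v$ is negligible. As the frame is uniformly invertible, $\Z\approx\delta^{-1}+\sum\E(\tilde v,\tilde v)^{1/2}$, the sum being over $j_1,\dots,j_m$. Proposition \ref{prop action} and Gronwall's lemma give
\[
\Z\lesssim\nu^{-5}\delta^{-1}e^{C\nu't}.
\]
For $T$ small we have $e^{C\nu't^*}\le\delta^{-1}$. Hence $\Z\lesssim\ve^2\nu^{-7}$, which proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm stab}}
We choose $m$ large, with $m\ge s+11$. We then choose $N$ large in terms of $m$ and $\kappa$, then $n$, and finally $T$ and $c$ small.

\step{1}{Existence.} Theorem \ref{thm LWP} provides a local solution $U$. Let $u=U-U^a$, and assume that $|u|_{m-2}\le\nu^2$ on $[0,t_0]$. Then $|u|_4^2\le|u|_{-1}|u|_9\le\nu^2|u|_{-1}$. By \eqref{diff}, \eqref{duh} and Gronwall's lemma, $|u|_{-1}\lesssim\mu^N/\nu$. Interpolating with Proposition \ref{prop high}, we obtain
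\[
|u|_{m-2}\lesssim(\mu^N/\nu)^{1/m}\,\nu^{-7}.
\]
This is less than $\nu^2/2$ if $N$ is large, because $\nu$ is bounded below by a power of $\mu$. The assumption therefore persists. It keeps $a\ge\frac12$ and $\zeta\ge-h_{\min}/2$, and $\psi$ stays in $L^2$ because $\partial_t\psi$ is bounded there. By Theorem \ref{thm LWP} the solution extends to $[0,t^*]$. Its bounds follow from those of $U^a$.

\step{2}{Proof of \eqref{error}.} System \eqref{model} reads $\partial_tW=\Lo(W+\Pi g_0(W))$, where
\[
g_0(\zeta,\psi)=\big(\tfrac12|\nabla\psi|^2,\,-\G_0^{-1}\nabla\cdot(\zeta\nabla\psi)\big)
\]
is the gradient of $H_3=\frac12\int\zeta|\nabla\psi|^2$. This is an ordinary differential equation in $\Pi\Hs$ which conserves $\frac12|W|^2+H_3(W)$. Since $\rho\le c$ is small, $W$ is global and $|W|\lesssim\rho$.

By the shape derivative formula, the quadratic part of $g$ is $g_0-(\frac12(\G_0\psi)^2,\zeta\,\G_0\psi)$. From \eqref{eq app} and $\ve\le\delta$ we get $\Lo U^a=O(\ve\delta)$ and $\Lo^2U^a=O(\ve\mu+\ve^2)$. So, for $U^a$, the functions $\G_0\psi$ and $\nabla\zeta$ have size $\ve\delta$, and $\nabla\G_0\psi$ has size $\ve\mu+\ve^2$. It follows that
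\[
f:=\Pi\big(g(U^a)+r-g_0(\Pi U^a)\big)=O\big(\ve^2(\ve+\mu)\big).
\]
The difference $w=W-\Pi U^a$ vanishes at $t=0$ and solves
\[
\partial_tw=\Lo\big((1+K)w+\Pi g_0(w)-f\big),\qquad K=\Pi\,dg_0(\Pi U^a).
\]
Identity \eqref{relE} holds with $F=-f$ if $H_3(w)$ is added on the left, and $|H_3(w)|\lesssim\rho|w|^2$. Since $\|\dot K\|\lesssim\nu$, we obtain $|w|\lesssim\rho(\ve+\mu)(\ve+\nu t)$. Finally $|U-\Pi U^a|_s\lesssim\rho\ve$, and \eqref{error} follows. \qed

\section{Instability above the threshold}\label{sec inst}

\subsection{Focusing bottoms}
Straightening the bottom shows that $\mathrm v_q$ depends analytically on $h\in C^1$, with values in every $C^k$. A closed orbit whose multiplier differs from $1$ persists under small perturbations of the field. So the focusing condition is open.

Consider \eqref{example}, that is, $h=1-\beta b$ with $b=\cos x_1+\sin x_1\cos x_2$, and take $q=(1,0)$. Expand $\Phi_q=x_1+\beta\phi_1+\beta^2\phi_2+O(\beta^3)$. The $\phi_j$ are periodic and harmonic, with $\partial_z\phi_j=0$ at $z=0$ and
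\[
\partial_z\phi_1=\partial_1b,\qquad\partial_z\phi_2=\nabla\cdot(b\nabla\phi_1)\qquad\text{at }z=-1 .
\]
Let $\alpha_1=1/\sinh1$ and $\alpha_2=1/(\sqrt2\sinh\sqrt2)$, and denote by a bar the average in $x_1$. Up to constants,
\begin{gather*}
\phi_1=\alpha_1\sin x_1\cosh z-\alpha_2\cos x_1\cos x_2\cosh(\sqrt2z),\\
\overline{\phi_2}=-\tfrac12\alpha_1\alpha_2\cosh\sqrt2\,\cos x_2\cosh z .
\end{gather*}
Since $b$ is even in $x_2$, the line $x_2=0$ is a closed orbit of $\mathrm v_q$. At $x_2=z=0$, the logarithm of its multiplier is
\begin{align*}
\int_0^{2\pi}\frac{\partial_2^2\Phi_q}{\partial_1\Phi_q}\dd x_1&=2\pi\beta^2\Big(\partial_2^2\overline{\phi_2}-\overline{\partial_2^2\phi_1\,\partial_1\phi_1}\Big)+O(\beta^3)\\
&=\pi\alpha_1\alpha_2(\cosh\sqrt2-1)\beta^2+O(\beta^3).
\end{align*}
It is nonzero for small $\beta\ne0$. This proves the first assertion of Theorem \ref{thm inst}.

\subsection{The long wave and the escape function}
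Let the bottom be focusing. Changing $q$ into $-q$ if necessary, we may assume that the closed orbit is attracting. Let $\gamma(y_1)$ be a lift of it to $\R^2$, parametrized by time. By Floquet theory, the variational equation along $\gamma$ has a solution $e^{-\lambda y_1}\mathbf n(y_1)$, with $\lambda>0$ and $\mathbf n$ periodic and transverse to $\gamma$. In the coordinates $x=\gamma(y_1)+y_2\mathbf n(y_1)$, which are valid for small $|y_2|$,
\begin{equation}\label{floq}
\mathrm v_q=\partial_{y_1}-\lambda y_2\partial_{y_2}+O(y_2^2).
\end{equation}

Choose a real function $\Psi$ with $\hat\Psi\in C_c^\infty(\R^2\setminus\{0\})$ and $\nabla\Psi(0)=q$. Let $U^\flat=(0,\psi^\flat)$, where
\[
\psi^\flat=\frac{\ve}{(2\pi)^2\delta}\int e^{i\delta\theta\cdot x}\varpi_{\delta\theta}(x)\hat\Psi(\theta)\dd\theta .
\]
It satisfies the hypothesis of Corollary \ref{cor data} for every $n_1$. Let $U^a$ be given by that corollary. The linear evolution multiplies the integrand by $\cos(t\omega(\delta\theta))$. By \eqref{bloch}, the velocity of $U^a$ therefore satisfies, for $0\le t\le1/\delta$,
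\begin{equation}\label{Vclose}
\sum_{|\alpha|\le1}\big|\partial^\alpha(V/\ve-\mathrm v_q)\big|\le C_\Psi\,\delta(1+|x|+t)+C\ve ,
\end{equation}
where $C_\Psi$ depends only on $\Psi$ and $h$.

Let $f$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\xi'$ be the variable dual to $y$, and set $k_t=\mu^{-2}e^{\lambda\ve t/2}$. For a small $r_0>0$, we define
\[
\mathfrak b_t(x,\xi)=f\Big(\frac{|y_1|}{1+2\ve t}\Big)\,f\Big(\frac{|y_2|}{r_0}\Big)\,f\Big(\frac{|\xi_1'|}{|\xi_2'|}\Big)\,f\Big(\frac{k_t}{|\xi_2'|}\Big),\qquad \mathfrak c_t=\partial_t\mathfrak b_t+\{V\cdot\xi,\mathfrak b_t\}.
\]
Here $\{V\cdot\xi,\cdot\}=V\cdot\nabla_x-\nabla_x(V\cdot\xi)\cdot\nabla_\xi$. The symbols $\mathfrak b_t$ and $\mathfrak c_t/\ve$ are bounded in $S^0$, for any fixed number of seminorms, and are supported in $|\xi|\gtrsim k_t$.

\begin{lemma}\label{lem esc}
There are $r_0,\tau_0>0$, depending only on $h$ and $\Psi$, such that $\mathfrak c_t\ge0$ for $0\le t\le\tau_0/\delta$ and $\mu$ small.
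\end{lemma}

\begin{proof}
On the support of $\mathfrak b_t$ we have $|x|\lesssim1+\ve t$. The right-hand side of \eqref{Vclose} is thus at most $r_0^2$ if $\tau_0$ and $\mu$ are small. By \eqref{floq}, the Hamiltonian flow of $V\cdot\xi$ satisfies there
\begin{gather*}
|\dot y_1|\le2\ve,\qquad\dot y_2=\ve\big(-\lambda y_2+O(r_0^2)\big),\\
\dot\xi_1'=O(\ve r_0|\xi_2'|),\qquad\dot\xi_2'=\ve\big(\lambda+O(r_0)\big)\xi_2' .
\end{gather*}
If $r_0$ is small, each of the four arguments of $f$ is nonincreasing along this flow whenever it lies in $[1,2]$. Hence $\mathfrak b_t$ is nondecreasing along the flow.
\end{proof}

\subsection{Proof of Theorem \ref{thm inst}}
Let $A=\mu^{N_1}$, where $N_1$ is large in terms of $n$ and $N$. We construct $U^a$ with a residual $O(\mu^{N_1+3})$, and with $U^a(0)$ a long wave of order $4n$. Define $t_*$ by
\[
e^{\lambda\ve t_*/2}=\mu^{-N_1-N}.
\]
Then $t_*$ is a constant multiple of $|\log\mu|/\ve$. If the constant $C$ of the theorem is large, $t_*\le\tau_0/\delta$. Note that
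\begin{equation}\label{small}
(\nu+\ve^2+\mu)\,t_*\longrightarrow0\qquad\text{as }\mu\to0 .
\end{equation}

\step{1}{The datum.} Let $\chi_1\ne0$ be a cut-off supported very close to $\gamma(0)$. Let $\xi_0=2\mu^{-2}\nabla y_2(\gamma(0))$, and set
\[
U_0=U^a(0)+v_0,\qquad v_0=\big(0,\ A\mu^{1/2}\chi_1(x)\cos(\xi_0\cdot x)\big).
\]
We have $|v_0|_{-1/4}\approx A$ and $|v_0|_k\lesssim A\mu^{-2k-1}$. The time derivatives at $t=0$ are Lipschitz functions of the datum, with a finite loss of derivatives. So $U_0$ is a long wave of order $n$ if $N_1$ is large. Since $\mathfrak b_0=1$ near $\mathrm{supp}\,\chi_1\times\{\pm\xi_0\}$,
\begin{equation}\label{init}
|\Op(\mathfrak b_0)v_0-v_0|_{-1/4}\lesssim\mu A .
\end{equation}

\step{2}{The linear regime.} Let $U$ be the solution, and let $u$ and $v$ be as in Observation \ref{obs diff}, so that $v(0)=v_0$. Let $t_1$ be the supremum of the times $t\le t_*$ up to which $U$ is smooth and $|U|_{10}<\mu^{-N}$. On $[0,t_1)$, interpolation gives
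\[
|u|_4^2\lesssim|u|_{-1}^{12/11}\mu^{-N},\qquad|u|_9\lesssim|u|_{-1}^{1/11}\mu^{-N}.
\]
We take $N_1\ge11(N+3)$. A continuity argument based on \eqref{diff} and \eqref{duh} then yields
\begin{equation}\label{linreg}
|v|_{-1/4}\lesssim A,\qquad|\D v|_{-1/4}\lesssim\mu^3A,\qquad|u|_9\lesssim\mu^3 .
\end{equation}
In particular, the depth and the Rayleigh--Taylor coefficient of $U$ stay bounded below. By Theorem \ref{thm LWP}, $U$ is smooth on a neighborhood of $[0,t_1]$. If $t_1<t_*$, then $|U(t_1)|_{10}=\mu^{-N}$ and the theorem is proved. We now assume that $t_1=t_*$ and derive a contradiction.

\step{3}{Transport of the action.} Let $\mathcal B=\Op(\mathfrak b_t)$ act on both components. Because of their supports, $\mu^{-1}\mathfrak b_t$ and $\mu^{-1}\mathfrak c_t$ are bounded in $S^{1/2}$. The symbolic calculus and Proposition \ref{prop DN}(iv) therefore give, in $\mathcal L(\Hs^{-1/4})$,
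\[
\|[\mathcal B,\A]\|\lesssim\mu,\qquad\big\|\partial_t\mathcal B+[\mathcal B,\T]-\Op(\mathfrak c_t)\big\|\lesssim\mu .
\]
The low frequencies of $\varphi$, which are not controlled in $L^2$, cause no difficulty here. They are annihilated by $\mathcal B$, and $\A$ and $\T$ see only their gradient. By \eqref{linreg},
\[
|\D(\mathcal Bv)-\Op(\mathfrak c_t)v|_{-1/4}\lesssim\mu A .
\]
Set $I(t)=\E(\mathcal Bv,v)$. We have $|\Op(\mathfrak c_t)v|_{-1/4}\lesssim\ve A$ and $|\Op(\mathfrak c_t)v|_{-3/4}\lesssim\mu A$. Hence \eqref{act1} and \eqref{act2} give
\[
\frac{\dd I}{\dd t}\ge\frac\pi2\big(\Op(\mathfrak c_t)v,v\big)_{-1/4}-C(\nu+\ve^2+\mu)A^2 .
\]
Conjugation by the multipliers which define $(\cdot,\cdot)_{-1/4}$ changes $\Op(\mathfrak c_t)$ by an operator of norm at most $C\mu$ on $L^2$. By Lemma \ref{lem esc}, the sharp G{\aa}rding inequality applies to $\mu^{-1}\mathfrak c_t$. So the first term on the right is at least $-C\mu A^2$. By \eqref{init}, $I(0)\gtrsim A^2$, and \eqref{small} then gives $I(t_*)\gtrsim A^2$.

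\step{4}{Conclusion.} Since $k_t\mathfrak b_t$ is bounded in $S^1$,
\[
A^2\lesssim I(t_*)\lesssim A\,|\mathcal Bv(t_*)|_{-1/4}\lesssim A\,k_{t_*}^{-1}|v(t_*)|_{3/4}.
\]
Thus $|v(t_*)|_{3/4}\gtrsim k_{t_*}A=\mu^{-N-2}$. This contradicts \eqref{diff} and \eqref{linreg}, and completes the proof. \qed

\appendix
\section{}

\subsection{On the properties of the Dirichlet--Neumann operator}\label{A1}

\begin{proof}[Proof of Proposition \ref{prop DN}]
In this proof $\nabla$ stands for $\nabla_{x,z}$.

\step{1}{Comparison with a flat bottom.} By restricting test functions, $\G_0$ lies between the operators of the flat bottoms of depths $h_{\min}$ and $h_{\max}$. Hence $(\G_0\psi,\psi)\approx\|\Pf\psi\|_{L^2}^2$.

Let $E\psi$ be the gradient of the minimizer in $\Omega_0$. Let $\mathcal R$ be the orthogonal projection of $L^2(\Omega_0)^3$ onto the gradients of functions vanishing at $z=0$. Let $E^\flat,\mathcal R^\flat,\G^\flat$ be the corresponding operators for the flat strip of depth $h_{\min}$. They are Fourier multipliers in $x$.

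For $\mathbf f$ supported in $\mathcal S$, each of $(E-E^\flat)\psi$ and $(\mathcal R-\mathcal R^\flat)\mathbf f$ is the gradient of a function $w$ which is harmonic in that strip and vanishes at $z=0$. By odd reflection and interior estimates, $\nabla w$ is bounded in every $H^k(\mathcal S)$ by $\|\Pf\psi\|_{L^2}$, respectively by $\|\mathbf f\|_{L^2}$. Moreover $(\G_0-\G^\flat)\psi$ and $-(E^*-E^{\flat*})\mathbf f$ are the corresponding traces $\partial_zw|_{z=0}$.

We combine these smoothing properties with the $L^2$ bounds at low frequencies, and use duality for $s<0$. We find that, for every real $s$,
\[
E\Pf^{-1}:H^s\to L^2_zH^s_x(\mathcal S),\qquad\mathcal R:L^2_zH^s_x(\mathcal S)\to L^2_zH^s_x(\mathcal S),\qquad\Pf^{-1}E^*:L^2_zH^s_x(\mathcal S)\to H^s
\]
are bounded, and that $\Pf^{-1}(\G_0-\G^\flat)\Pf^{-1}$ is smoothing.

\step{2}{Proof of {\rm(i)}.} The first assertion follows from Step 1. It implies that $\G_0-\langle D\rangle$ is bounded on every $\Hs^s$. This gives the equivalence of norms for $s\in\mathbb N$, and then for all $s$ by interpolation and duality. A bounded operator which commutes with the lattice translations acts separately on each Bloch fiber, with the same bound. It is therefore bounded for the Bloch--Wiener norms as well.

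\step{3}{Proof of {\rm(ii)} and {\rm(iii)}.} The minimizer for $\mathbf P$ satisfies $\nabla\phi=E\psi-\mathcal R\mathbf Q\nabla\phi$. Hence
\[
\G_{\mathbf P}=\G_0+E^*\mathbf Q(1+\mathcal R\mathbf Q)^{-1}E ,
\]
and (ii) follows from the Neumann series. Inserting $\mathbf Q=\mathbf P(\zeta)-I$, we write $V$, $B$ and $g$ as series of multilinear terms. Each term is made of products and of operators commuting with the lattice translations. In Bloch variables a product is a convolution in $\theta$, with values in the algebra $H^s(\mathbb T^2)$. By Young's inequality, we may measure all the factors in $L^1_\theta$, or any one of them in $L^2_\theta$ and the others in $L^1_\theta$. The constants grow geometrically with the degree, and at most two derivatives are lost. This proves (iii).

\step{4}{Proof of {\rm(iv)}.} Let $\phi,\phi'$ be the minimizers with traces $\varphi,\varphi'$, and let $\mathcal B=\chi(z)\Op(\mathfrak b)$. Using $\mathcal B\phi$ and $\mathcal B^*\phi'$ as test functions, we get
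\[
([\G_{\mathbf P},\Op(\mathfrak b)]\varphi,\varphi')=\int_{\mathcal S}[\mathbf P,\mathcal B]\nabla\phi\cdot\nabla\phi'+\mathbf P[\nabla,\mathcal B]\phi\cdot\nabla\phi'-\mathbf P\nabla\phi\cdot[\nabla,\mathcal B^*]\phi' .
\]
The three commutators have orders $\gamma-1$, $\gamma$ and $\gamma$ in $x$. By Steps 1 and 3, and integration in $z$ from the surface,
\[
\|\nabla\phi\|_{L^2_zH^{s-1/2}_x}+\|\phi\|_{L^2_zH^{s+1/2}_x}\lesssim\|\varphi\|_{H^s}.
\]
We use this with $s=\gamma-\frac14$ for $\phi$, and with $s=\frac14$ for $\phi'$.

\step{5}{Proof of {\rm(v)}.} The Bloch fiber of $\G_0$ is obtained by minimizing $\int|(\nabla_x+i\theta)\phi|^2+|\partial_z\phi|^2$ over periodic $\phi$. By comparison with flat bottoms, its first eigenvalue is comparable to $|\theta|^2$, and the second is bounded below. On a period cell $\|\phi\|_{L^2}\lesssim\|\phi|_{z=0}\|_{L^2}+\|\partial_z\phi\|_{L^2}$, so these forms depend analytically on $\theta$. The first eigenvalue $\omega(\theta)^2$ and the eigenfunction $\varpi_\theta$, with $\varpi_0=1$, are therefore analytic near $0$ \cite[Chapter VII]{Ka}. By elliptic regularity near $z=0$, this holds with values in every $C^k$. Differentiate the harmonic extension of $e^{i\theta\cdot x}\varpi_\theta$ at $\theta=0$ in the direction $q$. The result is harmonic, satisfies the Neumann condition on the whole boundary, and differs from $iq\cdot x$ by a periodic function. It is therefore $i\Phi_q$ up to a constant, which gives \eqref{bloch}.
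\end{proof}

\subsection{Classical results}
The next statement is a special case of the local existence theorem of Alazard, Burq and Zuily \cite{ABZ14} and of the blow-up criteria of de Poyferr\'e \cite{dP}. Neither requires any regularity of the bottom.

\begin{thm}\label{thm LWP}
Let $(\zeta_0,\psi_0)\in H^\infty\times H^\infty$. Assume that the fluid contains a strip of positive width below the surface, and that $\inf a>0$ at $t=0$. Then \eqref{WW} has a unique maximal smooth solution. If its lifespan is finite, then the width of the strip or $\inf a$ is not bounded below, or $\|(\zeta,\psi)\|_{H^5}$ is unbounded.
\end{thm}

We have also used the symbolic calculus for the classes $S^m=S^m_{1,0}$, with the standard quantization $\Op$, and the sharp G{\aa}rding inequality: if $0\le\mathfrak c\in S^1$, then $\mathrm{Re}\,(\Op(\mathfrak c)u,u)\ge-C\|u\|_{L^2}^2$. In all these results the constants involve finitely many seminorms of the symbols \cite[Section 18.1]{Ho}.

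\end{document}
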